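\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\Prob{\mathbb{P}}
\def\G{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cE{\mathcal{E}}
\def\Var{\mathrm{Var}}
\def\e{\epsilon}
\def\ka{\kappa}

\begin{document}
\title{Gaussian free field fluctuations in\\ the O'Connell-Yor directed random polymer model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $k$ non-intersecting paths in the O'Connell-Yor polymer model with $N$ levels, at a fixed temperature, when $k$ and the time are both proportional to $N$. We prove that the free energy, as a function of $k$ and time, has Gaussian fluctuations of order $N$. They are described by a Gaussian free field whose stiffness depends on the position and is determined by the ground state energy of the quantum Toda chain. In particular the linear statistics of the Whittaker measure obey a central limit theorem without normalization, as those of the Gaussian Unitary Ensemble (GUE) do. The proof rests on a convexity inequality, which reduces the fluctuations to the linearization of a limit shape equation.
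\end{abstract}

\section{Introduction}
The subject of this paper is the semi-discrete directed polymer of O'Connell and Yor~\cite{OY1}, with many paths. Let $B_1,\dots,B_N$ be independent standard Brownian motions and $B_j(s,t)=B_j(t)-B_j(s)$. A path from level $i$ to level $j$ in time $t$ is given by its jump times $0<s_i<\dots<s_{j-1}<t$, and it collects the weight $B_i(0,s_i)+B_{i+1}(s_i,s_{i+1})+\dots+B_j(s_{j-1},t)$. For $1\le k\le N$ and inverse temperature $\beta>0$, put
\begin{align}
Z_{N,k}(t)=\int e^{\beta(U_1+\dots+U_k)},\qquad L_k(t)=\log\frac{Z_{N,k}(t)}{Z_{N,k-1}(t)},\qquad Z_{N,0}=1.
\label{Z}
\end{align}
The integral is over families of $k$ paths which never occupy the same level, the $i$th going from level $i$ to level $N-k+i$ with weight $U_i$. The measure is Lebesgue measure on the $k(N-k)$ jump times.

At zero temperature the model belongs to random matrix theory. As $\beta\to\infty$, the $L_k(t)/\beta$ become the eigenvalues of a Hermitian Brownian motion~\cite{Ba,GTW,OY2}. The largest one has Tracy-Widom fluctuations. The spectrum as a whole is very rigid: sums $\sum_k\phi(x_k)$ over the rescaled eigenvalues are asymptotically Gaussian without normalization~\cite{Jo}, and in space-time they form a Gaussian free field~\cite{Sp,Is}. See~\cite{BF} for a discrete counterpart.

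For finite $\beta$, O'Connell~\cite{O} showed that $L=(L_1,\dots,L_N)$ is a diffusion associated with the quantum Toda chain. Its law at a fixed time is the Whittaker measure. One would like to know how much of the random matrix picture survives. For $L_1$ the answer is well understood. Borodin and Corwin found a Fredholm determinant for the Laplace transform of $Z_{N,1}$, which gives the Tracy-Widom limit~\cite{BC,BCF1}. Imamura and Sasamoto~\cite{IS} wrote the same transform as an average over a signed determinantal deformation of the GUE, and this line was continued in~\cite{IMS,CCl}. These identities concern only the first coordinate. As noted in~\cite{IS}, the Whittaker measure itself is not known to be determinantal, so the usual methods for its global fluctuations are not available.

In this paper we determine these fluctuations at every temperature. By Brownian scaling, $Z_{N,k}(t)$ has the law of $\beta^{-2k(N-k)}$ times the partition function with inverse temperature $1$ at time $\beta^2t$. We may therefore take $\beta=1$. Our result is
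\begin{align}
\frac1N\Big(\log Z_{N,\ka N}(\tau N)-\E\log Z_{N,\ka N}(\tau N)\Big)\ \longrightarrow\ \int_0^\ka h(\ka',\tau)\,d\ka',
\label{result}
\end{align}
jointly in $0\le\ka\le1$ and $\tau\ge0$, where $h$ is the Gaussian field with the formal weight
\begin{align}
\exp\Big(-\frac12\iint\big(h_\tau^2+P'(s_{\ka\ka})\,h_\ka^2\big)\,d\ka\,d\tau\Big).
\label{weight}
\end{align}
Here $s(\ka,\tau)$ is the limiting free energy and $P$ is the ground state pressure of the quantum Toda chain as a function of the mean gap. The precise statement is Theorem~\ref{main}.

The closest earlier work is the following. Johnston and O'Connell~\cite{JO} studied macroscopically many non-intersecting polymers and gave a formal variational description of the limit shape. Borodin, Corwin and Ferrari~\cite{BCF2} obtained a Gaussian field from $q$-Whittaker processes in a limit of small noise, where the interaction becomes linear. Dauvergne and Syed~\cite{DS} estimated the heights of the curves of large index in the KPZ line ensemble, which is a high temperature limit of~\eqref{Z}. The central limit theorems for gradient fields in~\cite{NS,GOS,Mi} concern uniformly convex potentials and a flat limit shape. In our problem the noise is of order one, the potential $e^x$ is not uniformly convex, and the limit shape is curved. A free field of variable stiffness is what the physics literature predicts for such interacting systems~\cite{BD}. To our knowledge it has not been established before for a polymer model at a fixed positive temperature.

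The main new tool is an exact inequality. If the law of $L$ is tilted by the exponential of a linear functional, then the mean of each $\log Z_{N,k}(t)$ is a \emph{convex} function of the tilt. This is an analogue of the Griffiths-Hurst-Sherman inequality~\cite{GHS}. It becomes visible when the Langevin dynamics of $L$ is written in terms of the partial sums $L_1+\dots+L_k$. Convexity traps the response to a tilt of size $1/N$, which determines the fluctuations, between the responses to small fixed tilts, which are governed by a law of large numbers. That trapping argument is classical for ferromagnets~\cite[Sec.~V.7]{El}. We also borrow coupling by Langevin dynamics from~\cite{FS}, monotonicity of gaps from~\cite{AH}, the use of log-concavity for line ensembles from~\cite{Wu}, and the test function method from the homogenization of nonlinear equations~\cite{CSW}.

In Sec.~2 we state the main result and deduce it from two propositions, one on convexity and one on linear response. The first is proved in Sec.~3, together with the other estimates at finite $N$. In Sec.~4 we establish the properties of the limit shape which we need, and in Sec.~5 we linearize its equation and prove the second proposition. Sec.~6 contains concluding remarks. Two technical proofs are placed in the appendices.

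\section{Main result}
\subsection{Definition and result}
We first introduce the pressure.

\begin{definition}
For $p_1,\dots,p_{n-1}>0$, let $E_n[p]$ be the bottom of the spectrum on $L^2(\R^n)$ of
\begin{align}
H_n[p]=-\frac12\sum_{k=1}^n\frac{\partial^2}{\partial x_k^2}+\sum_{k=1}^{n-1}\Big(e^{x_{k+1}-x_k}-p_k(x_{k+1}-x_k)\Big).
\end{align}
When all $p_k$ equal a number $p$ we write $E_n(p)$.
\end{definition}

\begin{lemma}\label{lemP}
The limit $g(p)=\lim_{n\to\infty}E_n(p)/n$ exists, and $-g'$ is a concave increasing bijection from $(0,\infty)$ to $\R$.
\end{lemma}

The proof is in Appendix~\ref{A}. We denote by $P:\R\to(0,\infty)$ the inverse function of $-g'$. It is convex and increasing, and its one-sided derivatives are positive. Let $D=(0,1)\times(0,\infty)$, with points $z=(\ka,\tau)$, and
\begin{align}
s_0(\ka,\tau)=\ka(1-\ka)\Big(\log\tau+\frac32\Big)+\frac{\ka^2}2\log\ka+\frac{(1-\ka)^2}2\log(1-\ka).
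\end{align}
Quantities indexed by $k$ are extended to non-integer $k$ by linear interpolation.

\begin{proposition}\label{shape}
The function $N^{-2}\,\E\log Z_{N,\ka N}(\tau N)$ converges locally uniformly on $[0,1]\times(0,\infty)$. Its limit $s$ is the only element of $W^{2,\infty}_{\rm loc}(D)$ such that, for some constant $C$,
\begin{align}
s_{\tau\tau}+P(s_{\ka\ka})=0\quad\text{a.e.},\qquad 0\le s-s_0\le\min\{\ka(1-\ka)\tau/2,\ C\sqrt\tau\}.
\label{pde}
\end{align}
For almost every $z\in D$, $P$ is differentiable at $s_{\ka\ka}(z)$. The function $c=P'(s_{\ka\ka})$ is bounded between positive constants on each compact subset of $D$.
\end{proposition}

Now we can give a meaning to~\eqref{weight}.

\begin{definition}
Let $\cH$ be the Hilbert space of functions $w\in H^1_{\rm loc}(D)$ with $w(\ka,\tau)=\int_0^\tau w_\tau(\ka,\tau')d\tau'$ and with finite squared norm
\begin{align}
\cE(w,w)=\iint_D\big(w_\tau^2+c\,w_\ka^2\big)\,d\ka\,d\tau.
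\end{align}
For $b\in L^2(0,1)$, the functional $w\mapsto\int_0^1b(\ka)w(\ka,\tau)d\ka$ has norm at most $\sqrt\tau\|b\|_2$ on $\cH$. The free field is the centered Gaussian family $h(b,\tau)$ whose covariance is the inner product of these functionals in the dual of $\cH$. We let $\G(\ka,\tau)$ be the continuous version of $h(1_{[0,\ka]},\tau)$.
\end{definition}

\begin{theorem}\label{main}
Let $\G_N(\ka,\tau)$ be the left hand side of~\eqref{result}, with $\G_N(\ka,0)=0$. For every $T>0$, $\G_N$ converges in law to $\G$ in $C([0,1]\times[0,T])$. All joint moments converge as well.
\end{theorem}

For the Whittaker measure this gives the analogue of Johansson's theorem~\cite{Jo}. Put $u=s_\ka$.

\begin{corollary}\label{cor}
Let $\phi\in C^2(\R)$ have bounded first and second derivatives, and let $\tau>0$. Then
\begin{align}
\sum_{k=1}^N\phi\Big(\frac{L_k(\tau N)}N\Big)-\E\sum_{k=1}^N\phi\Big(\frac{L_k(\tau N)}N\Big)\ \longrightarrow\ h\big(\phi'(u(\cdot,\tau)),\tau\big)
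\end{align}
in law, jointly for finitely many pairs $(\phi,\tau)$.
\end{corollary}

\noindent{\bf Remark.}
For the GUE the free field is usually attached to the eigenvalue counting function. Here the label $\ka$ is the natural coordinate. Indeed~\eqref{pde} gives $s(1/2,\tau)<0=s(0,\tau)=s(1,\tau)$ for small $\tau$. Then $u(\cdot,\tau)$ is not decreasing, so the $L_k$ are out of order on a macroscopic scale.

\subsection{Proof}
Write $\Delta a_k=a_{k+1}-2a_k+a_{k-1}$. To $L\in\R^N$ we associate
\begin{align}
Y_k=\sum_{j\le k}L_j-\frac kN\sum_{j\le N}L_j\quad(0\le k\le N),\qquad X_k=L_{k+1}-L_k=\Delta Y_k\quad(0<k<N).
\end{align}
Thus $Y_0=Y_N=0$. For the polymer, $Y_k=\log Z_{N,k}-k\bar B$ with $\bar B=N^{-1}\sum_jB_j$. The process $Y$ is a function of the $B_j-\bar B$, so it is independent of $\bar B$.

A \emph{force} is a family of continuous functions $f_k(t)$, $0<k<N$. If they have compact support in $t>0$, we define the tilted law
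\begin{align}
d\Prob^f=\frac{e^{F_f}\,d\Prob}{\E e^{F_f}},\qquad F_f=-\sum_k\int f_k(t)X_k(t)\,dt.
\end{align}
A \emph{linear functional} is a sum of integrals of the $L_k$ against finite signed measures of compact support in $t>0$. We write $\Var_0F$ for the variance which $F$ would have if $L$ were a standard Brownian motion started at time $0$.

\begin{proposition}\label{convex}
(i) For every linear functional $F$, we have $\log\E^fe^{F-\E^fF}\le\frac12\Var_0F$. For every Lipschitz $\Phi\in C^1(\R^N)$, we have $\Var\,\Phi(L(t))\le t\,\E|\nabla\Phi(L(t))|^2$.

(ii) For all $k$ and $t$, the map $f\mapsto\E^fY_k(t)$ is convex.
\end{proposition}

Fix $f\in C_c^\infty(D)$, and denote by the same letter the force $f_k(t)=f(k/N,t/N)$. Define
\begin{align}
s_N^\theta(\ka,\tau)=N^{-2}\,\E^{\theta f}Y_{\ka N}(\tau N),\qquad V_N(\theta,z)=s_N^\theta(z)-s_N^0(z).
\end{align}
Since $F_f=\sum_k\int(f_k-f_{k-1})L_k\,dt$, we have $\Var_0F_f\le CN^2$. The derivative $\partial_\theta V_N$ is $N^{-2}$ times the covariance of $Y$ and $F_f$ under $\Prob^{\theta f}$. Hence Proposition~\ref{convex} (i) and the Cauchy-Schwarz inequality give
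\begin{align}
|V_N(\theta,z)|\le C|\theta|\sqrt{\ka(1-\ka)\tau},\qquad|V_N(\theta,z)-V_N(\theta,z')|\le C_T|\theta|\,|z-z'|^{1/2}\quad(\tau,\tau'\le T).
\label{Vbound}
\end{align}

The candidate for the response is obtained from the Riesz theorem. Let $w^f\in\cH$ satisfy
\begin{align}
\cE(w^f,\eta)=\iint f_\ka\,\eta\quad\text{for all }\eta\in\cH,\qquad\text{and put}\quad v(\ka,\tau)=\int_0^\ka w^f(\ka',\tau)\,d\ka'.
\label{vdef}
\end{align}

\begin{proposition}\label{response}
For every $z\in D$,
\begin{align}
\limsup_{N\to\infty}V_N(\theta,z)\le\theta v(z)+o(|\theta|)\qquad\text{as }\theta\to0\text{ from either side}.
\end{align}
\end{proposition}

These two propositions are proved in Secs.~3 and~5. They imply the theorem as follows.

\smallskip\noindent{\bf Proof of Theorem~\ref{main}.}
By Proposition~\ref{convex} (i), the increment $\G_N(z)-\G_N(z')$ is sub-Gaussian with variance parameter at most $C_T|z-z'|$. So $\G_N$ is tight, and convergence of moments will follow from convergence in law.

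The process $\G_N(1,\tau)=\bar B(\tau N)$ is a standard Brownian motion, independent of $\hat\G_N=\G_N-\ka\,\G_N(1,\cdot)$. The same holds for $\G$ and $\hat\G=\G-\ka\,\G(1,\cdot)$, because $\cH$ is the orthogonal sum of the functions of $\tau$ alone and the functions with mean zero in $\ka$. It remains to identify the limit of $\hat\G_N$.

The function $V_N(\cdot,z)$ is convex and vanishes at $0$. For fixed $\lambda\ne0$, $\theta>0$ and large $N$, it follows that
\begin{align}
\frac{V_N(-\theta,z)}{-\theta}\le\frac{V_N(\lambda/N,z)}{\lambda/N}\le\frac{V_N(\theta,z)}{\theta}.
\end{align}
Let $N\to\infty$ and then $\theta\to0$. Proposition~\ref{response} bounds the right side from above and the left side from below. We obtain $NV_N(\lambda/N,z)\to\lambda v(z)$, and by~\eqref{Vbound} the convergence is locally uniform.

Summation by parts gives
\begin{align}
\xi_N:=\frac{F_f-\E F_f}{N}=-\int d\tau\,\frac1N\sum_k(N^2\Delta f_k)(\tau N)\,\hat\G_N(k/N,\tau).
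\end{align}
The mean of $\hat\G_N(z)$ under $\Prob^{\lambda f/N}$ is $NV_N(\lambda/N,z)$. Therefore
\begin{align}
\frac{d}{d\lambda}\log\E e^{\lambda\xi_N}=\E^{\lambda f/N}\xi_N\ \longrightarrow\ -\lambda\iint f_{\ka\ka}\,v=\lambda\,\cE(w^f,w^f),
\end{align}
boundedly for $\lambda$ in bounded sets. Thus $\xi_N$ is asymptotically normal with variance $\cE(w^f,w^f)$. By~\eqref{vdef}, this is the variance of $\iint f_{\ka\ka}\hat\G$.

So under every limit point of $\hat\G_N$, the integral against $f_{\ka\ka}$ has the same law as for $\hat\G$. By linearity in $f$, the joint laws agree too. These integrals determine a continuous function which vanishes at $\ka=0,1$. Hence the limit is $\hat\G$. \qed

\smallskip\noindent{\bf Proof of Corollary~\ref{cor}.}
Let $t=\tau N$ and $m_k=\E L_k(t)$. Apply Proposition~\ref{convex} (i) to $\Phi(x)=\sum_k[\phi(x_k/N)-\phi'(m_k/N)x_k/N]$. Since $\Var L_k(t)\le t$,
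\[
\Var\,\Phi(L(t))\le t\,\|\phi''\|_\infty^2N^{-4}\cdot Nt=O(1/N).
\]
So it suffices to treat $N^{-1}\sum_kb_k(L_k(t)-m_k)$ with $b_k=\phi'(m_k/N)$. For any coefficients $b_k$, the variance of this sum is at most $\tau N^{-1}\sum_kb_k^2$. For coefficients given by a step function, its limit is provided by Theorem~\ref{main}.

By Lemma~\ref{apriori} below, the functions $s_N^0(\cdot,\tau)$ are uniformly semiconcave. Their derivatives therefore converge, that is, $m_{\ka N}/N\to u(\ka,\tau)$ for $0<\ka<1$. Hence $b_{\ka N}\to\phi'(u(\ka,\tau))$ in $L^2(0,1)$, and approximation by step functions completes the proof. \qed

\section{Inequalities for the Toda chain}
\subsection{Toda bridges}
A \emph{Toda bridge} on $[t_1,t_2]$ with force $f$ is a Brownian bridge $L$ in $\R^N$ with deterministic endpoints, reweighted by
\begin{align}
\exp\Big(-\sum_{k=1}^{N-1}\int_{t_1}^{t_2}\big(e^{X_k}+f_kX_k\big)\,dt\Big).
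\label{bridge}
\end{align}

\begin{lemma}\label{lembridge}
Let $L$ and $L'$ be Toda bridges on $[t_1,t_2]$ with forces $f$ and $f'$.

(a) If $t_1=0$, then $L$ satisfies both inequalities of Proposition~\ref{convex} (i).

(b) For fixed endpoints, $\E Y_k(t)$ is a convex function of $f$.

(c) Let $\psi_k(t)$, $0\le k\le N$, be smooth functions such that $\psi_0,\psi_N\ge0$ and, for $0<k<N$, $\Delta\psi_k\le0$ and $f'_k-\partial_t^2\psi_k>f_k$. Then
\begin{align}
\E Y_k(t)\le\E Y'_k(t)+\psi_k(t)+\max_{j,\,i}\big(Y_j(t_i)-Y'_j(t_i)-\psi_j(t_i)\big)_+.
\label{compare}
\end{align}

(d) If $f=f'$ and $X_j(t_i)\le X'_j(t_i)$ for all $j$ and $i=1,2$, then $X_k(t)$ is stochastically dominated by $X'_k(t)$.

(e) $-\partial_t^2\,\E Y_k=\E e^{X_k}+f_k$ in the sense of distributions.
\end{lemma}

\noindent{\bf Proof.}
Replace the integral in~\eqref{bridge} by a Riemann sum of mesh $\delta$. The weight is at most $\exp(C\sup|X|)$, so dominated convergence allows us to let $\delta\to0$ at the end. The values of $L$ at the mesh points have a density which is Gaussian times log-concave.

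The Brascamp-Lieb inequality~\cite{BL} states that a density $e^{-U}$ with $U''\ge Q>0$ satisfies $\Var\,\Phi\le\E\langle\nabla\Phi,Q^{-1}\nabla\Phi\rangle$. Taking for $Q$ the Gaussian part gives the second inequality in (a). It also gives $\Var F\le\Var_0F$ under every tilt $e^{\lambda F}$, and integrating twice in $\lambda$ gives the first.

Next consider the Langevin diffusion for this density, with time variable $r$. The potential is strongly convex, so the diffusion converges to equilibrium together with its mean. Let $\partial_\delta^2$ be the second difference quotient in $t$. The drift of $L_k(t)$ is
\[
\partial_\delta^2L_k+(e^{X_k}+f_k)-(e^{X_{k-1}}+f_{k-1}),
\]
where the brackets with index $0$ or $N$ are absent. These terms telescope when summed over $k$, and we get
\begin{align}
dY_k(t)=\Big(\partial_\delta^2Y_k(t)+e^{\Delta Y_k(t)}+f_k(t)\Big)dr+dW_k(t).
\label{langevin}
\end{align}
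The noise $W$ does not depend on the force or the endpoints. The drift in~\eqref{langevin} has two properties. It is nondecreasing in every coordinate other than $Y_k(t)$ itself, so that ordered sub- and supersolutions driven by the same noise remain ordered. And it is jointly convex in $(Y,f)$.

By convexity, the average of the solutions with forces $f$ and $f'$ is a supersolution for the force $(f+f')/2$. This proves (b).

For (c), add the maximum in~\eqref{compare} to $\psi$, which preserves the hypotheses. Then $Y'+\psi\ge Y$ at $t=t_1,t_2$ and at $k=0,N$. For small $\delta$,
\[
\partial_\delta^2Y'_k+e^{\Delta Y'_k}+f'_k\ \ge\ \partial_\delta^2(Y'_k+\psi_k)+e^{\Delta(Y'+\psi)_k}+f_k .
\]
So $Y'+\psi$ is a supersolution for the force $f$, and (c) follows.

Applying $\Delta$ to~\eqref{langevin}, the drift of $X_k$ is $\partial_\delta^2X_k+e^{X_{k+1}}-2e^{X_k}+e^{X_{k-1}}+\Delta f_k$, again without the terms of index $0$ and $N$. It is nondecreasing in the other coordinates of $X$, which proves (d). Finally (e) says that the drift in~\eqref{langevin} has mean zero in equilibrium. \qed

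\subsection{The polymer as a limit of bridges}
Let $p_t(x,y)$ be the heat kernel of the open Toda chain $H_N[0]$, and let $\Psi_\lambda$ be the Whittaker functions. We use two known facts.

First, by~\cite[Theorem 3.1 and Sec.~8]{O}, the process $L$ of~\eqref{Z} is a diffusion with transition density $p_t(x,y)\Psi_0(y)/\Psi_0(x)$. On $t>0$ it is the limit in law, as $M\to\infty$, of the same diffusion started at $x_k=M(k-\frac{N+1}2)$. In particular, given its values outside an interval, $L$ is a Toda bridge with zero force (see also~\cite{CH}). Under $\Prob^f$ it is a Toda bridge with force $f$.

Second, the Plancherel theorem for the Toda chain~\cite{KL,O} gives
\begin{align}
p_t(x,y)=\int_{(i\R)^N}e^{t\sum_j\lambda_j^2/2}\,\Psi_{-\lambda}(x)\Psi_\lambda(y)\,\mathsf s_N(d\lambda),\qquad|\Psi_\lambda|\le\Psi_0,
\label{plancherel}
\end{align}
where $\mathsf s_N$ is the Sklyanin measure. Its density is a constant times $\prod_{j\ne k}\Gamma(\lambda_j-\lambda_k)^{-1}$.

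\smallskip\noindent{\bf Proof of Proposition~\ref{convex}.}
As $T\to\infty$, the integral~\eqref{plancherel} concentrates at $\lambda=0$, so that $p_T(x,y)\sim C_NT^{-N^2/2}\Psi_0(x)\Psi_0(y)$. Hence $p_{T-t}(y,0)/p_T(x,0)\to\Psi_0(y)/\Psi_0(x)$. By Scheff\'e's lemma, the Toda bridge from $x$ to $0$ on $[0,T]$ with zero force converges, on every bounded interval, to the diffusion started at $x$.

Letting $M\to\infty$ afterwards, we see that $\Prob$ is a limit in law of Toda bridges with $t_1=0$. By Lemma~\ref{lembridge} (a), linear functionals are uniformly sub-Gaussian about their means along this approximation. So their means and exponential moments converge, and $\Prob^f$ is the limit of the corresponding bridges with force $f$. Parts (a) and (b) of the lemma pass to the limit. \qed

\smallskip
The polymer representation gives the following bounds. Let $\sigma_k(t)=\E\log Z_{N,k}(t)=\E Y_k(t)$. The volume of the domain of integration in~\eqref{Z} is, by the hook length formula,
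\begin{align}
{\rm vol}_k(t)=t^{k(N-k)}\prod_{j=0}^{k-1}\frac{j!}{(N-1-j)!}.
\end{align}
By Stirling's formula, $N^{-2}\log{\rm vol}_{\ka N}(\tau N)\to s_0(\ka,\tau)$ locally uniformly on $[0,1]\times(0,\infty)$.

\begin{lemma}\label{apriori}
With $\ka=k/N$, $\tau=t/N$ and $0<k<N$, we have
\begin{gather}
0\le N^{-2}(\sigma_k-\log{\rm vol}_k)\le\min\{\ka(1-\ka)\tau/2,\ C\sqrt\tau\},\label{b0}\\
\ka(1-\ka)/\tau\le N^{-1}\sigma_k'\le\ka(1-\ka)/\tau+C/\sqrt\tau,\label{b1}\\
a(\ka,\tau)\le-\sigma_k''\le\ka(1-\ka)(\tau^{-2}+\tau^{-1}).\label{b2}
\end{gather}
Here $C$ is an absolute constant, and $a$ is independent of $N$ and bounded below by a positive constant on each compact subset of $D$. Moreover $\Delta\sigma_k(t)$ is nonincreasing in $t$, and $\Delta\sigma_k\le\log(-\sigma_k'')$.
\end{lemma}

\noindent{\bf Proof.}
By scaling, $\sigma_k(t)-\log{\rm vol}_k(t)=\varphi(\sqrt t)$, where $\varphi(b)=\E\log\langle e^{bU}\rangle$. The bracket is the uniform average over path families on $[0,1]$, and $U$ is their total weight minus $k\bar B(1)$. For each family, $U$ is a centered Gaussian variable of variance $q=k(N-k)/N$.

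The function $\varphi$ is smooth and convex, and $0\le\varphi(b)\le qb^2/2$ by Jensen's inequality. Therefore $0\le\varphi'(b)\le\varphi(2b)/b\le2qb$. Also $\varphi'\le\E\max U\le Ck\sqrt N$, because the maximal weight of a single path is distributed as the largest eigenvalue of a GUE matrix of size at most $N$~\cite{Ba,GTW}. These bounds give~\eqref{b0} and~\eqref{b1}. They also give the upper bound in~\eqref{b2}, since
\[
-\sigma_k''=\frac{k(N-k)}{t^2}+\frac{\varphi'(\sqrt t)}{4t^{3/2}}-\frac{\varphi''(\sqrt t)}{4t}.
\]

By Lemma~\ref{lembridge} (e), $-\sigma_k''=\E e^{X_k}$, and Jensen's inequality gives $\Delta\sigma_k=\E X_k\le\log(-\sigma_k'')$. By Lemma~\ref{lembridge} (d) and the limit $T\to\infty$, the gaps of the diffusion are stochastically increasing in the initial gaps. The polymer is the limit in which all initial gaps equal $M\to\infty$. So $X_k(t)$ for the polymer dominates $X_k(t)$ for the diffusion with any starting point. By the Markov property, $X_k(t)$ is stochastically decreasing in $t$.

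Thus $\Delta\sigma_k$ and $-\sigma_k''$ are nonincreasing. For any $\tau'>\tau$, this and~\eqref{b1} give
\[
-\sigma_k''(\tau N)\ge\frac{\sigma_k'(\tau N)-\sigma_k'(\tau'N)}{(\tau'-\tau)N}\ge\frac1{\tau'-\tau}\Big[\ka(1-\ka)\Big(\frac1\tau-\frac1{\tau'}\Big)-\frac C{\sqrt{\tau'}}\Big].
\]
On a compact subset of $D$, the right side is uniformly positive for a large fixed $\tau'$. \qed

\subsection{The stationary chain}
Let $p:[0,1]\to(0,\infty)$ be a step function and $p_k=p(k/N)$. In the variables $X_1,\dots,X_{N-1}$ the potential of $H_N[p]$ is confining, so there is a positive normalized ground state $\Omega$. The associated stationary diffusion has marginal law $\Omega^2dX$. On any interval it is a mixture of Toda bridges with force $-p_k$. We call it the \emph{stationary chain}. Define $s^p(\ka)$ by
\begin{align}
(s^p)''=P^{-1}(p(\ka)),\qquad s^p(0)=s^p(1)=0.
\end{align}

\begin{lemma}\label{lemstat}
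For the stationary chain, $\E\max_k|N^{-2}Y_k(t)-s^p(k/N)|\to0$ as $N\to\infty$.
\end{lemma}

This is proved in Appendix~\ref{A}.

\section{The limit shape}
\subsection{The equation}
By Lemma~\ref{apriori}, the functions $s_N^0$ are locally uniformly Lipschitz in $\tau$ and semiconcave in $\ka$. Near $\ka=0,1$ they are controlled by~\eqref{b0}. Together with~\eqref{Vbound}, this shows that for each $\theta$ the sequence $s_N^\theta$ is precompact for locally uniform convergence on $[0,1]\times(0,\infty)$. We will show that the limit points solve
\begin{align}
\hat s_{\tau\tau}+P(\hat s_{\ka\ka})+\theta f=0\qquad\text{in }D.
\label{forced}
\end{align}
Recall that a continuous $\hat s$ is a viscosity \emph{subsolution} if $\varphi_{\tau\tau}+P(\varphi_{\ka\ka})+\theta f\ge0$ wherever a smooth $\varphi$ touches $\hat s$ locally from above. A \emph{supersolution} satisfies the opposite inequality wherever $\varphi$ touches from below.

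\begin{lemma}\label{lemvisc}
Every limit point $\hat s$ of $s_N^\theta$ is a viscosity sub- and supersolution of~\eqref{forced}.
\end{lemma}

\noindent{\bf Proof.}
Suppose that $\varphi$ touches $\hat s$ from above at $z_0=(\ka_0,\tau_0)$, and that $\varphi_{\tau\tau}+P(\varphi_{\ka\ka})+\theta f<0$ there. We may assume that $\varphi$ is a quadratic polynomial and that the touching is strict. We first extend it to all values of $\ka$ by setting
\begin{align}
\Phi=\varphi+K(\ka-\ka_0)^4\big(1-K'(\tau-\tau_0)^2\big).
\label{Phi}
\end{align}
Choose $K$ so that $\varphi+\frac K2(\ka-\ka_0)^4>\hat s$, except at $z_0$, for all $\ka\in[0,1]$ and $\tau$ near $\tau_0$. Then choose $K'$ so that $\Phi_{\tau\tau}+P(\Phi_{\ka\ka})+\theta f<0$ on the whole segment $\tau=\tau_0$.

For small $\delta$, on the strip $\Sigma=[0,1]\times[\tau_0-\delta,\tau_0+\delta]$ we have $\Phi>\hat s$ except at $z_0$. By continuity there is also a positive step function $p(\ka)$ such that
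\begin{align}
P(\Phi_{\ka\ka})<p(\ka)<-\Phi_{\tau\tau}-\theta f\qquad\text{on }\Sigma.
\label{between}
\end{align}
Let $2\eta>0$ be the minimum of $\Phi-\hat s$ on $\partial\Sigma$, and put
\[
\psi_k(t)=N^2\big(\Phi(k/N,t/N)-s^p(k/N)-\eta\big).
\]
The first inequality in~\eqref{between} says that $\Phi-s^p$ is concave in $\ka$, so $\Delta\psi_k\le0$. The second says that $-p_k-\partial_t^2\psi_k>\theta f_k$. Since $\hat s=s^p=0$ at $\ka=0,1$, we also have $\psi_0,\psi_N\ge0$.

Take $Y$ with law $\Prob^{\theta f}$ and an independent stationary chain $Y'$. Condition on their values at the times $(\tau_0\pm\delta)N$, apply~\eqref{compare}, and average. By Proposition~\ref{convex} (i), $\E\max_k|Y_k-\E Y_k|=O(N\sqrt{\log N})$ at these times. With Lemma~\ref{lemstat}, this shows that the last term of~\eqref{compare} has mean $o(N^2)$. In the limit we get $\hat s(z_0)\le\Phi(z_0)-\eta$, which is a contradiction.

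For the supersolution property, reverse the sign of $K$ in~\eqref{Phi} and both inequalities in~\eqref{between}. The function $p$ can still be taken positive, because $P>0$. Now apply~\eqref{compare} with the roles of $Y$ and $Y'$ exchanged and with $N^2(s^p-\Phi-\eta)$ in place of $\psi$, where $2\eta=\min_{\partial\Sigma}(\hat s-\Phi)$. \qed

\subsection{Regularity}
The function $P$ is convex, but we have not excluded corners. The second part of the next lemma makes them harmless.

\begin{lemma}\label{lemreg}
Every limit point $s$ of $s_N^0$ belongs to $W^{2,\infty}_{\rm loc}(D)$ and satisfies~\eqref{pde}. Every level set of $s_{\ka\ka}$ has Lebesgue measure zero.
\end{lemma}

\noindent{\bf Proof.}
We work on a compact subset of $D$. By Lemma~\ref{apriori}, $a_1\le-s_{\tau\tau}\le C$ with $a_1>0$, and $s_{\ka\ka}\le C$, in the sense of distributions. The same lemma shows that $s_\tau$ is concave in $\ka$ and bounded. Hence $|s_{\ka\tau}|\le C$.

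To bound $s_{\ka\ka}$ from below, suppose that a parabola with second derivative $-K$ touches $s(\cdot,\tau_0)$ from above at $\ka_0$. With $x=\ka-\ka_0$ and $y=\tau-\tau_0$, there is then an affine function $\ell$, equal to $s$ at $(\ka_0,\tau_0)$, such that near this point
\[
s\le\ell-\frac K2x^2+C|xy|-\frac{a_1}2y^2\le\ell-\Big(\frac K2-\frac{C^2}{a_1}\Big)x^2-\frac{a_1}4y^2.
\]
The subsolution property gives $P(-K+2C^2/a_1)\ge a_1/2$. Since $P(-\infty)=0$, this bounds $K$. So $s$ is uniformly semiconvex in $\ka$, and $s\in W^{2,\infty}_{\rm loc}$. Such a function is twice differentiable almost everywhere, and there the viscosity inequalities give the equation. The bounds in~\eqref{pde} come from~\eqref{b0}.

The function $u=s_\ka$ is locally Lipschitz and solves $u_{\tau\tau}+\partial_\ka P(u_\ka)=0$ weakly. On bounded intervals, the slopes of $P$ lie between positive constants. So the difference quotients of $u$ are bounded solutions of uniformly elliptic equations in divergence form. The Caccioppoli inequality gives $u\in H^2_{\rm loc}$, and
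\[
u_{\tau\tau}+P'_+(u_\ka)\,u_{\ka\ka}=0\quad\text{a.e.},
\]
where $P'_+$ is the right derivative. The map $\ka+i\tau\mapsto u_\ka-iu_\tau$ thus has Jacobian $P'_+(u_\ka)u_{\ka\ka}^2+u_{\ka\tau}^2$, which is locally comparable to $|D^2u|^2$. In other words it is locally quasiregular.

A locally quasiregular map of a plane domain is either constant or has nonzero Jacobian almost everywhere~\cite[Secs.~3.7 and 5.5]{AIM}. Our map is not constant, since $0<P(u_\ka)\le\ka(1-\ka)(\tau^{-2}+\tau^{-1})$ by~\eqref{b2}. On a level set of $u_\ka$, the gradient of $u_\ka$ vanishes almost everywhere, and so does the Jacobian. Hence the level set is null. \qed

\subsection{Comparison and uniqueness}
We need a comparison principle which allows an error that is small only in $L^2$. Its proof is given in Appendix~\ref{B}.

\begin{lemma}\label{lemabp}
Let $U\subset D$ be a closed rectangle and $K>0$. There are $r_0,C_U>0$, depending only on $U$ and $K$, with the following property. Let $\hat s$ be a viscosity subsolution of~\eqref{forced}. Let $\bar s\in W^{2,\infty}_{\rm loc}(D)$ and a function $r$ satisfy, almost everywhere in a neighborhood of $U$,
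\begin{align}
\bar s_{\ka\ka}\ge-K,\qquad\bar s_{\tau\tau}+P(\bar s_{\ka\ka})+\theta f\le r,\qquad0\le r\le r_0.
\end{align}
Then $\max_U(\hat s-\bar s)\le\max_{\partial U}(\hat s-\bar s)+C_U\|r\|_{L^2(U)}$.
\end{lemma}

We will apply it on the rectangles $U_\delta=[\delta,1-\delta]\times[\delta,1/\delta]$.

\smallskip\noindent{\bf Proof of Proposition~\ref{shape}.}
Let $s$ and $\hat s$ be two solutions of~\eqref{pde} in $W^{2,\infty}_{\rm loc}(D)$. By Bony's maximum principle, an almost everywhere solution in this class is a viscosity solution. Given $\e>0$, the bounds in~\eqref{pde} give $\hat s\le s+\e(1+\tau)$ on $\partial U_\delta$ for small $\delta$. Lemma~\ref{lemabp} with $\bar s=s+\e(1+\tau)$ and $r=0$ extends this inequality to $U_\delta$. Thus $\hat s\le s$, and by symmetry they are equal.

By Lemma~\ref{lemreg} all limit points of $s_N^0$ are such solutions, so the sequence converges. The convex function $P$ has at most countably many corners, and the corresponding level sets of $s_{\ka\ka}$ are null. The bounds on $c$ follow from the local boundedness of $s_{\ka\ka}$. \qed

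\section{The linear response}
We first derive the equation satisfied by the function $v$ of~\eqref{vdef}. Taking for $\eta$ a function of $\tau$ alone shows that $w^f$ has mean zero in $\ka$. So $v$ vanishes at $\ka=0,1$. It is continuous, and the Cauchy-Schwarz inequality gives
\begin{align}
|v|\le C\sqrt{\ka(1-\ka)\tau}.
\label{vbound}
\end{align}
Next take $\eta=\int_\ka^1\chi(\ka',\tau)d\ka'$ with $\chi\in C_c^\infty(D)$. Integrating by parts in $\ka$, we get $\iint(v_\tau\chi_\tau-c\,v_{\ka\ka}\chi)=\iint f\chi$, that is,
\begin{align}
v_{\tau\tau}+c\,v_{\ka\ka}+f=0.
\label{linear}
\end{align}
This is the formal linearization of~\eqref{forced} at $s$. Since $v_\ka=w^f\in H^1_{\rm loc}$, equation~\eqref{linear} shows that $v\in H^2_{\rm loc}(D)$.

\smallskip\noindent{\bf Proof of Proposition~\ref{response}.}
Fix $z=(\ka,\tau)\in D$ and $\e>0$. Let $\hat s$ be any limit point of $s_N^\theta$. By~\eqref{Vbound} and~\eqref{vbound}, we can choose a rectangle $U=U_\delta$ containing $z$, independent of $\theta$ and $\hat s$, such that
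\begin{align}
|\hat s-s-\theta v|\le|\theta|\,\e(1+\tau)\qquad\text{on }\partial U.
\label{boundary}
\end{align}
Choose $K$ with $s_{\ka\ka}\ge1-K$ near $U$, and let $r_0$ and $C_U$ be given by Lemma~\ref{lemabp}. By mollifying $v$ we find a smooth $\tilde v$ with
\[
\max_U|\tilde v-v|\le\e,\qquad C_U\,\|\tilde v_{\tau\tau}+c\,\tilde v_{\ka\ka}+f\|_{L^2(U)}\le\e.
\]
Now put
\begin{align}
\bar s=s+\theta\tilde v+|\theta|\,\e(2+\tau),\qquad r=\big|\theta\tilde v_{\tau\tau}+P(s_{\ka\ka}+\theta\tilde v_{\ka\ka})-P(s_{\ka\ka})+\theta f\big|.
\end{align}
By~\eqref{pde} we have $\bar s_{\tau\tau}+P(\bar s_{\ka\ka})+\theta f\le r$, and by~\eqref{boundary} we have $\hat s\le\bar s$ on $\partial U$.

As $\theta\to0$, the ratio $r/|\theta|$ stays bounded near $U$. By Proposition~\ref{shape} it converges almost everywhere to $|\tilde v_{\tau\tau}+c\,\tilde v_{\ka\ka}+f|$. So for small $|\theta|$ we have $\bar s_{\ka\ka}\ge-K$, $r\le r_0$ and $C_U\|r\|_{L^2(U)}\le2\e|\theta|$. Lemmas~\ref{lemvisc} and~\ref{lemabp} then give
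\[
\hat s(z)\le s(z)+\theta v(z)+|\theta|\,\e(5+\tau).
\]
The smallness required of $\theta$ does not depend on the limit point $\hat s$. Since $s_N^0\to s$ and $\e$ is arbitrary, the proposition follows. \qed

\section{Conclusion}
At every temperature, the free energy of macroscopically many non-intersecting O'Connell-Yor polymers fluctuates as an integrated Gaussian free field. The global Gaussian behavior of the GUE thus persists for the Whittaker measure. The temperature enters through the stiffness $P'(s_{\ka\ka})$.

The role played by determinants at zero temperature is taken here by the order and convexity of the drift in~\eqref{langevin}. These properties hold for any nearest neighbor potential whose derivative is increasing and convex. The polymer structure was used only to start the process and to obtain Lemma~\ref{apriori}. The inequality also says something about the partition function studied in~\cite{IS}. Approximating a force concentrated at one time, Proposition~\ref{convex} (ii) shows that $\frac{d}{d\theta}\log\E Z_{N,k}(t)^\theta$ is a convex function of $\theta\in\R$.

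The pressure $P$ is defined here through a ground state energy. Sutherland's asymptotic Bethe ansatz~\cite{Su} describes it by a linear integral equation, which we neither use nor prove. We have also not treated a single coordinate $L_k(t)$ in the bulk, for which~\eqref{weight} suggests a variance of order $\log N$.

\appendix
\section{Proofs of Lemmas~\ref{lemP} and~\ref{lemstat}}\label{A}
\noindent{\bf Proof of Lemma~\ref{lemP}.}
Cut the chain at the $j$th gap, and let $E_L$ and $E_R$ be the ground state energies of the two pieces. Replacing the potential of that gap by its minimum gives
\[
E_n[p]\ge E_L+E_R+p_j-p_j\log p_j.
\]
For an upper bound we use the variables $X_k$, in which the kinetic form is $\frac12\sum_k\int(\partial_{X_k}\Psi-\partial_{X_{k-1}}\Psi)^2$, with $\partial_{X_0}=\partial_{X_n}=0$. Take the product of the two ground states and a real normalized $\chi(X_j)$ with $\chi\in C_c^\infty$. The cross terms vanish because $\int\chi\chi'=0$. Hence
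\begin{align}
E_n[p]\le E_L+E_R+\int\chi'^2+\int(e^x-p_jx)\chi^2.
\label{glue}
\end{align}
So the energy is additive up to a bounded error. It follows that $E_n(p)=ng(p)+O(1)$. For a fixed step function $p$, likewise,
\begin{align}
E_N[p]=N\int_0^1g(p(\ka))\,d\ka+O(1).
\label{additive}
\end{align}

The function $g$ is concave, since $H_n[p]$ is affine in $p$. Cutting every gap gives
\[
p-p\log p\le g(p)\le\int\chi'^2+\int(e^x-px)\chi^2
\]
for every $\chi$. Taking $\chi$ wide and far to the left, we get $g(0+)=0$. The lower bound then gives $g'(0+)=+\infty$. Taking $\chi$ far to the right, we get $g(p)/p\to-\infty$ as $p\to\infty$.

Now consider the Toda bridge with $n$ particles on $[0,T]$, with zero endpoints and constant force $-p$. Let $\mathcal Z_T(p)$ be its normalizing constant. Since $\sum_kX_k=-Y_1-Y_{n-1}$,
\[
\frac{d}{dp}\log\mathcal Z_T(p)=-\int_0^T\E(Y_1+Y_{n-1})\,dt,
\]
and this is concave in $p$ by Lemma~\ref{lembridge} (b). Moreover $T^{-1}\log\mathcal Z_T(p)\to-E_n(p)$. The class of convex functions with concave derivative is closed under pointwise limits, so it contains $-g$. Thus $-g'$ is concave and nondecreasing, with limits $-\infty$ at $0$ and $+\infty$ at $\infty$. It is therefore an increasing bijection. \qed

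\smallskip\noindent{\bf Proof of Lemma~\ref{lemstat}.}
Let $I\subset[0,1]$ be an interval on which $p$ is constant, and let $\Sigma_I=\sum_{k/N\in I}X_k$. This is a difference of two coordinates of $L$, so $|\nabla\Sigma_I|^2=2$. For a bounded $1$-Lipschitz function $\chi$ and $\Psi=\chi(\Sigma_I)\Omega$, we then have
\[
\langle\Psi,(H_N[p]-E_N[p])\Psi\rangle=\tfrac12\E|\nabla\chi(\Sigma_I)|^2\le1.
\]
On the other hand, for small $\e\ne0$ we have $H_N[p]-\e\Sigma_I=H_N[p+\e1_I]\ge E_N[p+\e1_I]$. Combining the two inequalities,
\[
\e\,\E\big[\chi(\Sigma_I)^2(\Sigma_I-y_\e)\big]\le1,\qquad\text{where}\quad y_\e=\frac{E_N[p]-E_N[p+\e1_I]}\e.
\]
For $\e>0$ take $\chi(y)=\min\{1,(y-y_\e)_+\}$. This gives $\E(\Sigma_I-y_\e)_+\le1+1/\e$. In the same way $\E(y_{-\e}-\Sigma_I)_+\le1+1/\e$. By~\eqref{additive}, $y_{\pm\e}/N\to-|I|g'(p)$ when first $N\to\infty$ and then $\e\to0$. Hence
\begin{align}
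\E\Big|\frac{\Sigma_I}N-\int_IP^{-1}(p(\ka))\,d\ka\Big|\to0.
\label{lln}
\end{align}
Also $N^{-1}\sum_k\E|X_k|\le C$, because $E_N[p]\le CN$ and $e^x-p_kx\ge|x|/C-C$.

Finally $N^{-2}Y_k=-N^{-1}\sum_jG(k/N,j/N)X_j$, where $G(\ka,\ka')=\min(\ka,\ka')(1-\max(\ka,\ka'))$ is Lipschitz. Approximate $G$ uniformly by functions which are constant in $\ka'$ on the intervals of a fine partition, and apply~\eqref{lln} to each interval. This proves the lemma. \qed

\section{Proof of Lemma~\ref{lemabp}}\label{B}
This is the Aleksandrov-Bakelman-Pucci argument~\cite[Ch.~3]{CC}. We give it because the equation is not uniformly elliptic. Let $c_0>0$ be the left derivative of $P$ at $-K-1$, and put $r_0=c_0/3$.

Since $P$ is convex, Jensen's inequality shows that mollification preserves the hypotheses on $\bar s$. It replaces $r$ by its mollification plus a uniformly small term coming from $f$. So we may assume that $\bar s$ is smooth and that $r$ is continuous with $r<c_0$.

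Let $W=\hat s-\bar s$. Suppose that $W$ has a second order superjet at a point, with Hessian $M\le0$. The subsolution property of $\hat s$ and the inequality for $\bar s$ give
\[
|M_{\tau\tau}|+P(\bar s_{\ka\ka})-P(\bar s_{\ka\ka}-|M_{\ka\ka}|)\le r.
\]
By convexity, $P(x)-P(x-y)\ge c_0\min(y,1)$ for $x\ge-K$ and $y\ge0$. As $r<c_0$, we conclude that $|M_{\tau\tau}|\le r$ and $|M_{\ka\ka}|\le r/c_0$. Therefore
\begin{align}
\det M\le r^2/c_0.
\label{det}
\end{align}

Let $W^\e$ be the sup-convolution of $W$ over a slightly larger rectangle. It is semiconvex and converges uniformly to $W$ on $U$. For a semiconvex function, the Aleksandrov estimate states that
\[
\max_UW^\e\le\max_{\partial U}W^\e+\frac{{\rm diam}\,U}{\sqrt\pi}\Big(\int_\Gamma\det D^2W^\e\Big)^{1/2},
\]
where $\Gamma$ is the set on which $W^\e$ agrees with its concave envelope over $U$. At almost every point of $\Gamma$, the matrix $D^2W^\e$ exists and is nonpositive. It is the Hessian of a superjet of $W$ at a point within distance $O(\sqrt\e)$. We insert~\eqref{det}, use the continuity of $r$, and let $\e\to0$. This gives the lemma with $C_U={\rm diam}\,U/\sqrt{\pi c_0}$. \qed

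\end{document}
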